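\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bangle}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\newcommand{\bRic}{\overline{\Ric}}
\allowdisplaybreaks

\title[Uniqueness of Ricci flow out of cones]{Uniqueness of Ricci Flow out of Cones and through the Feldman--Ilmanen--Knopf Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

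\begin{document}

\begin{abstract}
We show that an asymptotically conical expanding gradient Ricci soliton of dimension $n\geq 3$, with nonnegative sectional curvature and scalar curvature less than $\frac{n-2}{2}$, is the only Ricci flow with scalar curvature bounded below that comes out of its cone. The competing flow may have any topology, and need not be self-similar, K\"ahler or nonnegatively curved. As a consequence, the Ricci flow continues in exactly one way through the Feldman--Ilmanen--Knopf blow-down singularity, in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

An expanding gradient soliton, or \emph{expander}, is a complete connected manifold $(N^n,\bar g)$ with a function $f$ such that $2\bRic+\bar g=2\bar\nabla^2 f$. If $\Phi_\tau$ is the flow of $-\bar\nabla f$, then $\bar g(t)=t\,\Phi_{\log t}^*\bar g$ solves the Ricci flow for $t>0$. When the expander is asymptotic to a cone, that cone is the initial value of this flow.

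Flows out of cones matter because a singularity modelled on an asymptotically conical shrinking soliton leaves a cone behind, and the flow has to be restarted from it. The basic example is due to Feldman--Ilmanen--Knopf \cite{FIK}. Their shrinker lives on the blow-up of $\CC^m$ at the origin and contracts the exceptional divisor to the vertex of a cone. They continued the flow on $\CC^m$ by one of the expanders of Cao \cite{Cao}. This singularity occurs on closed four-manifolds \cite{Max}. If Ricci flow through singularities is to be well posed, this continuation must be the only one.

The uniqueness of expanders with a given cone was studied by Chodosh \cite{Cho}. Adapting the method of Brendle \cite{Bre}, he proved that an expander with positive sectional curvature that is asymptotic to a round cone is rotationally symmetric. Chodosh--Fong \cite{CF} proved a K\"ahler analogue. Deruelle \cite{Der} showed that a cone with nonnegative curvature operator and simply connected link has exactly one expander with nonnegative curvature operator. Recently, Flower--Lee--Schulze \cite{FLS} proved uniqueness from singular initial data among flows with nonnegative sectional curvature and scale-invariant bounds. Among K\"ahler expanders, uniqueness is due to Conlon--Deruelle--Sun \cite{CDS}.

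Each of these results assumes that the competitor is itself nonnegatively curved or K\"ahler. In dimension three, Chan--Ma--Zhang \cite{CMZ} removed the curvature assumption from Chodosh's theorem by means of Hamilton--Ivey pinching. In higher dimensions, a flow need not inherit the properties of its cone. Angenent--Knopf \cite{AK} found shrinkers in dimensions five and higher with several expanding continuations, on different manifolds. Bamler--Chen--Conlon \cite{BCC} found a non-K\"ahler expander with a K\"ahler cone, and Deruelle--Ozuch--Schulze \cite{DOS} found flows out of cones that are not self-similar. We prove a uniqueness theorem in which the sectional curvature hypothesis is placed on one known solution only.

Let $(\Sigma,\gamma)$ be a closed connected manifold of dimension $n-1\geq2$, and give $\cC=(0,\infty)\times\Sigma$ the metric $g_\cC=dr^2+r^2\gamma$.

\begin{defi}\label{defi:out}
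Let $g(t)$, $t\in(0,T]$, be a complete Ricci flow on a connected manifold $M$, with bounded curvature on compact subintervals of $(0,T]$. It \emph{comes out of $\cC$} if $\cC$ is embedded in $M$ as an open set so that the following hold.
\begin{enumerate}
\item The function $r$, extended by zero, is continuous and proper on $M$, and $g(t)\to g_\cC$ in $C^\infty_{\mathrm{loc}}(\cC)$ as $t\to0$.
\item The vertex carries no volume: $\lim_{\delta\to0}\limsup_{t\to0}\vol_{g(t)}\{r\leq\delta\}=0$.
\item The scalar curvature is bounded below on $M\times(0,T]$.
\end{enumerate}
\end{defi}

The curvature may blow up at any rate as $t\to0$. Condition (3) is natural for a continuation through a singularity, since Ricci flow preserves lower scalar curvature bounds.

An expander is \emph{asymptotic to $\cC$} if the complement of a relatively compact open set is identified with $\{r\geq r_0\}$ so that $\bar\nabla f=\frac12r\partial_r$ and $r^k|\nabla^k(\bar g-g_\cC)|\to0$ as $r\to\infty$, for all $k$. The first requirement is only a choice of coordinates; see \cite{BC}. Our main result is the following.

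\begin{theo}\label{theo:main}
Let $(N^n,\bar g,f)$, $n\geq3$, be an expander asymptotic to $\cC$, with nonnegative sectional curvature and with scalar curvature
\begin{equation}\label{eq:threshold}
\bar R<\frac{n-2}{2}.
\end{equation}
If $(M,g(t))$ is any Ricci flow coming out of $\cC$, then the identity of $\cC$ extends to a diffeomorphism $\phi:M\to N$ with $\phi^*\bar g(t)=g(t)$ for all $t\in(0,T]$. Moreover, every expander asymptotic to $\cC$ is isometric to $(N,\bar g)$.
\end{theo}

We check the hypotheses in two cases in the appendix. The first settles the question raised above.

\begin{coro}\label{coro:FIK}
Let $m\geq2$, and let $\cC$ be the asymptotic cone of the Feldman--Ilmanen--Knopf shrinker on the blow-up of $\CC^m$. Then Cao's expander on $\CC^m$ is the only Ricci flow coming out of $\cC$.
\end{coro}

The second is a condition on the link alone and involves no symmetry.

\begin{coro}\label{coro:link}
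Let $\gamma$ be a metric on $S^{n-1}$ with curvature operator at least $1$ and $\tr_\gamma g_{S^{n-1}}<2n-3$, where $g_{S^{n-1}}$ is the unit round metric. Then exactly one Ricci flow comes out of the cone over $\gamma$.
\end{coro}

The trace condition holds in every dimension if $\gamma>\frac23g_{S^{n-1}}$. We do not know whether \eqref{eq:threshold} can be dropped from Theorem \ref{theo:main}. It fails for very narrow cones, so the theorem does not contain the results of \cite{Cho,Der,FLS}.

There is also a version for closed manifolds. Let $(Z,g_0)$ be a Riemannian manifold which, outside a compact set, is a finite disjoint union of ends $\{0<r<r_0\}\subset\cC_i$, on which $r^k|\nabla^k(g_0-g_{\cC_i})|\to0$ as $r\to0$ for all $k$. Put $r=r_0$ on the rest of $Z$. A Ricci flow on a closed manifold $M\supset Z$ \emph{comes out of $Z$} if (1)--(3) hold with $(Z,g_0)$ in place of the cone, and each component of $\{r<r_0\}$ contains exactly one end of $Z$. Flows starting from such spaces were constructed by Gianniotis--Schulze \cite{GS}.

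\begin{theo}\label{theo:closed}
Suppose that each $\cC_i$ is as in Theorem \ref{theo:main}, for instance a Feldman--Ilmanen--Knopf cone. Let $(M_1,g_1(t))$ and $(M_2,g_2(t))$, $t\in(0,T]$, come out of $Z$ and satisfy $|\Rm|\leq\alpha/t$ and $\mathrm{inj}\geq\sqrt{t/\alpha}$ for some $\alpha$. Then there is a diffeomorphism $\Psi:M_1\to M_2$ with $\Psi^*g_2(t)=g_1(t)$ for all $t$.
\end{theo}

The proof of Theorem \ref{theo:main} first shows that the expander is the smallest flow out of the cone, and then that no flow has more volume. This is the pattern of Topping's uniqueness proof on surfaces \cite{Top}. For the first step we use the harmonic map heat flow, which preserves distance non-increasing maps between Ricci flows when the target is nonnegatively curved. We take this observation from Bamler--Brendle \cite{BB} and Lee--Tam \cite{LT}. The second step needs a lower bound for the scalar curvature of the unknown flow in terms of that of the expander. This bound, Proposition \ref{prop:scalar}, is the main new ingredient. It is a nonlinear relative of the linear trace Harnack inequality of Chow--Hamilton \cite{CH}, and it rests on Hamilton's Harnack expression \cite{Ham} for the target.

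The paper is organized as follows. Section \ref{sect:asympt} describes the two flows away from the vertex. Section \ref{sect:PDE} derives the evolution equation behind the scalar curvature bound. We construct the map in Section \ref{sect:map} and prove the bound in Section \ref{sect:scalar}. None of this uses \eqref{eq:threshold}, which enters in the volume comparison of Section \ref{sect:main}. Theorem \ref{theo:closed} is proved in Section \ref{sect:closed}, and the corollaries in the appendix.

\section{Asymptotic geometry}\label{sect:asympt}

Until Section \ref{sect:closed}, $(N,\bar g,f)$ is an expander with nonnegative sectional curvature asymptotic to $\cC$, and $(M,g(t))$ comes out of $\cC$. Barred quantities refer to $\bar g(t)$. We write $\Box=\partial_t-\Delta$, and integrals over $M$ are taken with respect to $g(t)$.

Normalize $f$ by $|\bar\nabla f|^2+\bar R=f$, and put $f_t=f\circ\Phi_{\log t}$ and $X=\bar\nabla f_t$. Then
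\begin{equation}\label{eq:soliton}
\bar\nabla^2f_t=\bRic+\frac{\bar g}{2t},\qquad \partial_tf_t=-|X|^2,\qquad |X|^2+\bar R=\frac{f_t}{t}.
\end{equation}
The function $f$ is uniformly convex, so it has a single critical point $o$ and $N$ is diffeomorphic to $\RR^n$. Since $X(\bar R)=-2\bRic(X,X)\leq0$,
\begin{equation}\label{eq:kappa}
0\leq\bar R(\cdot,t)\leq\frac\kappa t,\qquad\text{where }\kappa:=\bar R(o,1)=\min f.
\end{equation}

On any expander asymptotic to $\cC$, the flow $\Phi_\tau$ acts near infinity by $r\mapsto e^{-\tau/2}r$. We use it to extend the coordinates to an embedding of all of $\cC$. The self-similar flow then satisfies (1) and (2) of Definition \ref{defi:out}, by scaling. On $N$ the image of $\cC$ is $N\setminus\{o\}$, and $\bar g(t)\leq g_\cC$ there because $\bRic\geq0$. From now on $\cC$ is a subset of both $M$ and $N$.

\begin{lemm}\label{lemm:outer}
There is $\Lambda\geq1$ such that, on $\{r^2\geq\Lambda t\}$ and for all $k,l\geq0$,
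\[
|\nabla^k\Rm_{g(t)}|\leq C_kr^{-2-k},\qquad |\nabla^k(g(t)-\bar g(t))|\leq C_{k,l}\,r^{-k}(t/r^2)^l.
\]
Only condition \textup{(1)} of Definition \ref{defi:out} is needed here.
\end{lemm}

\begin{proof}
We use Perelman's pseudolocality theorem \cite{Per} in the form given in \cite{Lu}. It says that if a complete flow of bounded curvature initially has $|\Rm|\leq\rho^{-2}$ on a ball $B(x,\rho)$ of volume at least $v\rho^n$, then $|\Rm|\leq(\epsilon\rho)^{-2}$ at $x$ for time $(\epsilon\rho)^2$, where $\epsilon=\epsilon(n,v)$. Apply this from time $s$, with $\rho$ a small fixed multiple of $r(x)$, and let $s\to0$. This gives the first estimate for $k=0$. Shi's local estimates, with bounds on the initial derivatives, give it for all $k$.

The same estimates hold for $\bar g(t)$. So on each region $\{\rho\leq r\leq 2\rho\}$, rescaled to unit size, both flows are smooth up to $t=0$ with bounds independent of $\rho$. The equation determines their Taylor series at $t=0$ from $g_\cC$, and Taylor's theorem gives the second estimate.
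\end{proof}

We will enlarge $\Lambda$ finitely many times. Set $\eta_t=\min\{1,(t/r^2)^n\}$ and $R_-=\max\{-R,0\}$.

\begin{lemm}\label{lemm:volume}
We have $\vol_{g(t)}\{r\leq\delta\}\leq C\delta^n$ for all $\delta>0$, and $\int_M\eta_t\leq Ct^{n/2}$. Moreover, $R\geq0$.
\end{lemm}

\begin{proof}
Let $R\geq-c$, with $c\geq0$. The volume form grows by at most a factor $e^{cT}$, so the first claim follows from (1) and (2). The second follows by summing over dyadic annuli.

By Lemma \ref{lemm:outer} and $\bar R\geq0$, we have $R_-\leq C\eta_t/t$. Hence $\int_MR_-\leq Ct^{n/2-1}$, which tends to zero with $t$. Since $\Box R_-\leq0$ weakly, integration against cutoffs in $r$ gives $\frac{d}{dt}\int_MR_-\leq c\int_MR_-$. Thus $R_-=0$.
\end{proof}

\begin{lemm}\label{lemm:expander}
The self-similar flow of any expander asymptotic to $\cC$ comes out of $\cC$.
\end{lemm}

\begin{proof}
Only (3) remains to be checked. By Lemma \ref{lemm:outer}, $R_-$ decays faster than any power of $r$. From $\Box R\geq\frac2nR^2$ we get, with $p=n/2>1$,
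\[
\frac{d}{dt}\int R_-^p\leq-p(p-1)\int_{\{R<0\}}R_-^{p-2}|\nabla R|^2.
\]
The left side vanishes by scale invariance. So $R_-$ is constant in space, and hence zero.
\end{proof}

\section{A Harnack PDE for maps between Ricci flows}\label{sect:PDE}

Let $\phi_t:(M,g(t))\to(N,\bar g(t))$ solve the harmonic map heat flow $\partial_t\phi=\Delta\phi$. For an orthonormal frame $\{e_i\}$ on $M$, define
\[
u=\bar g^{-1}-\sum_id\phi(e_i)\otimes d\phi(e_i),\qquad A=\bangle{u,\bRic},
\]
where tensors on $N$ are evaluated along $\phi$. The eigenvalues of $u$ are $1-\lambda_i^2$, where the $\lambda_i$ are the singular values of $d\phi$. So $u\geq0$ exactly when $\phi_t$ is $1$-Lipschitz. For a time-dependent function $\bar\psi$ on $N$, the chain rule gives
\begin{equation}\label{eq:chain}
\Box(\bar\psi\circ\phi)=(\bar\Box\bar\psi)\circ\phi+\bangle{u,\bar\nabla^2\bar\psi}.
\end{equation}
For $\xi\in TN$, let $K_\xi(a,b)=\bangle{\overline{\Rm}(a,\xi)\xi,b}$. This form is nonnegative and has trace $\bRic(\xi,\xi)$.

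On any Ricci flow, put
\[
H(\psi)=2\partial_t\psi-|\nabla\psi|^2+R,\qquad E(\psi)=\Ric+\nabla^2\psi.
\]
The standard formulas $\Box\partial_t\psi=\partial_t\Box\psi+2\bangle{\Ric,\nabla^2\psi}$, $\ \Box|\nabla\psi|^2=2\bangle{\nabla\psi,\nabla\Box\psi}-2|\nabla^2\psi|^2$ and $\Box R=2|\Ric|^2$ add up to
\begin{equation}\label{eq:H}
\Box H(\psi)=2|E(\psi)|^2+2(\partial_t-\nabla_{\nabla\psi})\Box\psi.
\end{equation}
Identities of this kind are familiar from \cite{Per,CaoH}. The next lemma evaluates Hamilton's Harnack expression on the expander.

\begin{lemm}\label{lemm:target}
Let $\bar\psi$ be a time-dependent function on $N$, let $\xi=\bar\nabla\bar\psi$, and put
\[
\cM(\bar\psi)=2(\partial_t-\bar\nabla_\xi)\bar E(\bar\psi)-\bar\nabla^2\bar H(\bar\psi).
\]
At a point where $\bar E(\bar\psi)=0$, we have $\cM(\bar\psi)=2K_{\xi+X}-\frac1t\bRic$.
\end{lemm}

\begin{proof}
We omit the bars. For any $\psi$,
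\begin{align*}
\partial_t\nabla_i\nabla_j\psi&=\nabla_i\nabla_j\partial_t\psi+(\nabla_iR_{jk}+\nabla_jR_{ik}-\nabla_kR_{ij})\xi^k,\\
\tfrac12\nabla^2|\nabla\psi|^2&=(\nabla^2\psi)^2+\nabla_\xi\nabla^2\psi+K_\xi.
\end{align*}
By \eqref{eq:soliton}, $\nabla_iR_{kj}-\nabla_kR_{ij}=\bangle{\Rm(e_i,e_k)X,e_j}$, and therefore
\[
(\nabla_iR_{jk}+\nabla_jR_{ik}-2\nabla_kR_{ij})\xi^k=(K_{\xi+X}-K_\xi-K_X)_{ij}.
\]
Combining these formulas gives
\[
\tfrac12\cM(\psi)=\cM_0+(\nabla^2\psi)^2+K_{\xi+X},
\]
where $\cM_0=\partial_t\Ric-\frac12\nabla^2R-K_X$ does not depend on $\psi$.

To compute $\cM_0$, take $\psi=-f_t$. Then $\xi=-X$, $E=-\frac{g}{2t}$ and $H=f_t/t$, so $\cM=\frac1t\Ric+\frac{g}{2t^2}$. Since $(\nabla^2f_t)^2=\Ric^2+\frac1t\Ric+\frac{g}{4t^2}$, we find $\cM_0=-\Ric^2-\frac1{2t}\Ric$. The lemma follows on substituting $\nabla^2\psi=-\Ric$.
\end{proof}

Let $\sigma$ be a function on $M$ with $\Box\sigma=A$, and let $\theta\in(0,1)$ be a constant. For $\xi\in\phi^*TN$, define
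\begin{equation}\label{eq:Q}
Q(\xi)=R+\theta\Big(2\partial_t\sigma-\bar R\circ\phi+2\bangle{\xi,\partial_t\phi}+|\xi|^2\Big)-\theta^2|\nabla\sigma+d\phi^*\xi|^2,
\end{equation}
where $d\phi^*$ is the adjoint of $d\phi$.

\begin{prop}\label{prop:PDE}
Suppose that $\xi$ is a critical point of $Q$ in the fiber over $(x,t)$. Let $\bar\psi$ be a function with $\bar\nabla\bar\psi=\xi$ and $\bar\nabla^2\bar\psi=-\bRic$ at $(\phi_t(x),t)$. Then, at $(x,t)$,
\[
\Box\big[Q(\bar\nabla\bar\psi\circ\phi)\big]\geq2\theta\bangle{u,K_{\xi+X}}-\frac{\theta A}{t}.
\]
\end{prop}

\begin{proof}
Set $\psi=\theta(\bar\psi\circ\phi+\sigma)$. Near $(x,t)$ we have
\[
Q(\bar\nabla\bar\psi\circ\phi)=H(\psi)-\theta\bar H(\bar\psi)\circ\phi,\qquad
\Box\psi=\theta(\bar\Box\bar\psi)\circ\phi+\theta\bangle{u,\bar E(\bar\psi)}.
\]
The second identity uses \eqref{eq:chain} and $\Box\sigma=A$.

Criticality of $\xi$ means that $\partial_t\phi-d\phi(\nabla\psi)=-\xi$ at $(x,t)$. At that point, then, $\partial_t-\nabla_{\nabla\psi}$ acts as $\partial_t-\bar\nabla_\xi$ on quantities pulled back from $N$. Since $\bar E(\bar\psi)$ vanishes there, no derivative of $u$ appears in \eqref{eq:H}, which becomes
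\[
\Box H(\psi)=2|E(\psi)|^2+2\theta(\partial_t-\bar\nabla_\xi)\bar\Box\bar\psi+2\theta\bangle{u,(\partial_t-\bar\nabla_\xi)\bar E(\bar\psi)}.
\]
On the other hand, \eqref{eq:chain} and \eqref{eq:H} on $N$ give
\[
\Box\big(\bar H(\bar\psi)\circ\phi\big)=2(\partial_t-\bar\nabla_\xi)\bar\Box\bar\psi+\bangle{u,\bar\nabla^2\bar H(\bar\psi)}.
\]
Hence $\Box[Q(\bar\nabla\bar\psi\circ\phi)]=2|E(\psi)|^2+\theta\bangle{u,\cM(\bar\psi)}$, and Lemma \ref{lemm:target} finishes the proof.
\end{proof}

\section{A maximum principle for the harmonic map heat flow}\label{sect:map}

\begin{prop}\label{prop:map}
There is a smooth solution $\phi_t:(M,g(t))\to(N,\bar g(t))$, $t\in(0,T]$, of the harmonic map heat flow such that each $\phi_t$ is $1$-Lipschitz and surjective. On $\{r^2\geq\Lambda t\}$, in normal coordinates of $g_\cC$ and for all $k,l\geq 0$, it satisfies
\begin{equation}\label{eq:map}
|\nabla^k(\phi_t-\id)|\leq C_{k,l}\,r^{1-k}(t/r^2)^l.
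\end{equation}
\end{prop}

\begin{proof}
Let $\delta_j\to0$. By Lemma \ref{lemm:outer} there are times $s_j\to0$ with $g(s_j)\geq(1-\delta_j)^2g_\cC$ on $\{r\geq\delta_j\}$. Send $\{r\leq\delta_j\}$ to $o$, and send any other point $(r,\omega)$ to $((1-2\delta_j)(r-\delta_j),\omega)$. Since $\bar g(s_j)\leq g_\cC$, this map has Lipschitz constant less than $1$ at time $s_j$. Mollifying near $\{r=\delta_j\}$ gives a smooth $1$-Lipschitz map whose derivatives are all bounded.

Both flows have bounded geometry on $[s_j,T]$. So there is a harmonic map heat flow $\phi^j$ starting from this map at time $s_j$, and it continues as long as its differential stays bounded. For this standard theory, and for the interior estimates used below, see \cite{CZ,LT,Lee}. With Uhlenbeck's time derivative $\nabla_t$, the Bochner formula is
\begin{equation}\label{eq:Bochner}
\big((\nabla_t-\Delta)\phi^*\bar g\big)(e,e)=-2|\nabla d\phi(e,\cdot)|^2-2\bangle{u,K_{d\phi(e)}}.
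\end{equation}
The Ricci curvature of $M$ has cancelled against $\partial_tg$. If $\lambda$ is the largest singular value, then $u\geq(1-\lambda^2)\bar g^{-1}$. Because $K\geq0$, we get $\Box\lambda^2\leq Ct^{-1}\lambda^2(\lambda^2-1)$ in the barrier sense wherever $\lambda\geq1$. The maximum principle gives $\lambda\leq1$, so $\phi^j$ exists on $[s_j,T]$ and is $1$-Lipschitz.

Interior estimates at scale $\sqrt{t-s_j}$ give $|\partial_t\phi^j|\leq C(t-s_j)^{-1/2}$ on $\{r^2\geq4\Lambda t\}$. The metrics $\bar g(t)$ decrease in $t$, so on this set
\[
d_{\bar g(t)}\big(\phi^j_t(x),\phi^j_{s_j}(x)\big)\leq C\sqrt t.
\]
The maps $\phi^j$ are therefore locally bounded. A subsequence converges smoothly on compact subsets of $M\times(0,T]$ to a $1$-Lipschitz solution $\phi$, with $d_{\bar g(t)}(\phi_t(x),x)\leq C\sqrt t$ on $\{r^2\geq4\Lambda t\}$.

Now enlarge $\Lambda$ and rescale a region $\{\rho\leq r\leq2\rho\}$ to unit size. In coordinates, $\phi$ solves a semilinear parabolic system whose coefficients are smooth up to $t=0$. It has bounded gradient and attains the initial value $\id$ continuously. Hence it is smooth up to $t=0$, with bounds independent of $\rho$. By Lemma \ref{lemm:outer}, the identity map solves the same system up to an error that vanishes to infinite order at $t=0$. The two maps thus have the same Taylor series in $t$, which gives \eqref{eq:map}.

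Finally, \eqref{eq:map} shows that $\phi_t$ is proper and has degree one modulo $2$. So it is surjective.
\end{proof}

We fix this $\phi$. Combining \eqref{eq:map} with \eqref{eq:kappa}, Lemma \ref{lemm:outer} and $R\geq0$, we obtain on all of $M$
\begin{equation}\label{eq:eta}
0\leq\tr u\leq C\eta_t,\qquad 0\leq A\leq\frac{C\eta_t}{t},\qquad(\bar R\circ\phi-R)_+\leq\frac{C\eta_t}{t}.
\end{equation}

\begin{lemm}\label{lemm:times}
There is a sequence of times $s\to0$ along which
\[
\int_M\Big((\bar R\circ\phi-R)_++|\Delta\phi|^2\Big)\longrightarrow0.
\]
\end{lemm}

\begin{proof}
The integral of the first term is $O(s^{n/2-1})$, by \eqref{eq:eta} and Lemma \ref{lemm:volume}. The trace of \eqref{eq:Bochner} gives $\Box\tr u\geq2|\nabla d\phi|^2$, so
\[
2\int_s^{2s}\!\!\int_M|\nabla d\phi|^2\leq\int_M\tr u\,\Big|_{t=2s}+\int_s^{2s}\!\!\int_MR\,\tr u.
\]
On $[s,2s]$ we have $\tr u\leq C\eta_s$. Also $R\geq0$, and $\int_s^{2s}R\,d\vol_{g(t)}\,dt\leq d\vol_{g(s)}$ pointwise. So the right side is $O(s^{n/2})$. At some time in $[s,2s]$, therefore, $\int_M|\Delta\phi|^2=O(s^{n/2-1})$.
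\end{proof}

\section{A maximum principle for the scalar curvature}\label{sect:scalar}

\begin{prop}\label{prop:scalar}
There are smooth functions $\sigma,b\geq0$ on $M\times(0,T]$, integrable at each time, such that $\Box\sigma=A$,
\begin{equation}\label{eq:b}
\int_Mb(\cdot,t)\leq\int_0^t\frac1\tau\int_MA(\cdot,\tau)\,d\tau,
\end{equation}
and
\begin{equation}\label{eq:scalar}
R\geq\bar R\circ\phi-2\partial_t\sigma-b.
\end{equation}
\end{prop}

\begin{proof}
Let $s$ be one of the times in Lemma \ref{lemm:times}. On $M\times[s,T]$, take the bounded solutions of
\[
\Box\sigma_s=A,\qquad\Box b_s=A/t,\qquad\Box w_s=0,
\]
with $\sigma_s=b_s=0$ and $w_s=(\bar R\circ\phi-R)_++|\Delta\phi|^2$ at time $s$. All three are nonnegative. Fix $\theta\in(0,1)$, define $Q$ by \eqref{eq:Q} using $\sigma_s$, and set
\[
\widetilde Q(\xi)=Q(\xi)+\theta b_s+\frac{\theta}{1-\theta}w_s.
\]
We claim that $\widetilde Q\geq0$.

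Since $u\geq0$, the quadratic part of $\widetilde Q$ is at least $\theta(1-\theta)|\xi|^2$. At time $s$ we have $\nabla\sigma_s=0$ and $\partial_t\sigma_s=A\geq0$. Using $R\geq0$, we find at that time
\[
\theta^{-1}\widetilde Q(\xi)\geq R-\bar R\circ\phi+2\bangle{\xi,\Delta\phi}+(1-\theta)|\xi|^2+\frac{w_s}{1-\theta}\geq0.
\]
At spatial infinity, $A$ and its derivatives tend to zero uniformly on $[s,T]$. By bounded geometry, so do $\sigma_s$ and its derivatives. The same is true of $R$, $\bar R\circ\phi$ and $\partial_t\phi$. Hence $\liminf_{r\to\infty}\min_\xi\widetilde Q\geq0$, uniformly in time.

If the claim fails, then for some $\delta>0$ the function $\widetilde Q+\delta t$ attains a negative minimum at some $(x,t,\xi)$ with $t>s$. This $\xi$ is a critical point of $Q$. Choose $\bar\psi$ as in Proposition \ref{prop:PDE}. The function $\widetilde Q(\bar\nabla\bar\psi\circ\phi)+\delta t$ has a minimum at $(x,t)$, so there
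\[
0\geq\Box\big[\widetilde Q(\bar\nabla\bar\psi\circ\phi)+\delta t\big]\geq2\theta\bangle{u,K_{\xi+X}}+\delta>0.
\]
This contradiction proves the claim. Taking $\xi=0$, we get
\begin{equation}\label{eq:approx}
R\geq\theta\Big(\bar R\circ\phi-2\partial_t\sigma_s-b_s-\frac{w_s}{1-\theta}\Big).
\end{equation}

We now let $s\to0$. As $R\geq0$, the heat equation does not increase $L^1$ norms. So $w_s(\cdot,t)\to0$ in $L^1$, by Lemma \ref{lemm:times}. By Duhamel's formula $b_s$ satisfies \eqref{eq:b}, and $\sigma_s$ satisfies the same bound without the factor $1/\tau$. These bounds are finite, because $\int_MA\leq C\tau^{n/2-1}$ and $n\geq3$.

The functions $\sigma_s$ and $b_s$ increase as $s$ decreases, and their increments solve the heat equation. They therefore converge, smoothly on compact subsets of $M\times(0,T]$, to functions $\sigma$ and $b$. Letting $s\to0$ and then $\theta\to1$ in \eqref{eq:approx} gives \eqref{eq:scalar}.
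\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sect:main}

Let $J=\lambda_1\cdots\lambda_n\in[0,1]$ be the Jacobian of $\phi_t$. For a bounded function $\zeta\geq0$ on $N$ with bounded gradient, define
\[
[\zeta]=\lim_{L\to\infty}\bigg(\int_{\{r\leq L\}\subset M}\zeta\circ\phi\;d\vol_{g(t)}-\int_{\{r\leq L\}\subset N}\zeta\;d\vol_{\bar g(t)}\bigg).
\]
The limit exists by Lemma \ref{lemm:outer} and \eqref{eq:map}. By surjectivity and \eqref{eq:map}, the image of $\{r\leq L\}$ contains $\{r\leq L-L^{-n}\}$ when $L$ is large. The area formula then gives
\begin{equation}\label{eq:area}
[\zeta]\geq\int_M(\zeta\circ\phi)(1-J).
\end{equation}
Let $D(t)=[1]$, the excess volume of $g(t)$ over $\bar g(t)$. By \eqref{eq:area} and Lemmas \ref{lemm:outer} and \ref{lemm:volume}, we have $0\leq D(t)\leq Ct^{n/2}$. In particular,
\[
D_*:=\sup_{0<t\leq T}t^{-n/2}D(t)<\infty.
\]

\begin{lemm}\label{lemm:AMGM}
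We have $A\leq(\bar R\circ\phi)(1-J)$.
\end{lemm}

\begin{proof}
We may assume that $\bar R>0$ at the point in question. Let $\rho_i$ be the diagonal entries of $\bRic$ in an eigenbasis of $u$. Nonnegative sectional curvature gives $0\leq2\rho_i\leq\bar R$. By the weighted arithmetic--geometric mean inequality and $\lambda_i\leq1$,
\[
1-\frac{A}{\bar R}=\sum_i\frac{\rho_i}{\bar R}\lambda_i^2\geq\prod_i\lambda_i^{2\rho_i/\bar R}\geq J.\qedhere
\]
\end{proof}

Put $I(t)=\int_M(\bar R\circ\phi)(1-J)$. Lemma \ref{lemm:AMGM}, \eqref{eq:kappa} and \eqref{eq:area} give
\begin{equation}\label{eq:AI}
\int_MA\leq I\leq\frac\kappa tD,\qquad[\bar R]\geq I.
\end{equation}
In \eqref{eq:scalar}, write $\partial_t\sigma=\Delta\sigma+A$ and integrate against a cutoff $\chi(r/L)$. Since $\sigma$ is integrable and $|\Delta\chi(r/L)|\leq CL^{-2}$, the term $\Delta\sigma$ disappears as $L\to\infty$. Thus
\[
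\int_M(\bar R\circ\phi-R)\leq2\int_MA+\int_Mb.
\]
By Lemma \ref{lemm:outer} we may differentiate $D$ under the limit. Using \eqref{eq:AI} and \eqref{eq:b}, we obtain
\[
D'(t)=\int_M(\bar R\circ\phi-R)-[\bar R]\leq I+\int_Mb\leq\frac\kappa tD(t)+\kappa\int_0^t\frac{D(\tau)}{\tau^2}\,d\tau.
\]
The right side is at most $\frac{n}{n-2}\kappa D_*t^{n/2-1}$. Integrating from $t=0$ yields
\[
D_*\leq\frac{2\kappa}{n-2}\,D_*.
\]
By \eqref{eq:threshold} we have $2\kappa<n-2$, so $D_*=0$.

Now \eqref{eq:area} gives $J\equiv1$. All singular values of $d\phi$ are at most $1$, so $\phi_t$ is a local isometry. Since $M$ is complete and connected and $N$ is simply connected, $\phi_t$ is an isometry. Consequently $\partial_t\phi=\Delta\phi=0$, and \eqref{eq:map} shows that $\phi$ is the identity on $\cC$. The statement about expanders follows from Lemma \ref{lemm:expander}. \qed

\section{Proof of Theorem \ref{theo:closed}}\label{sect:closed}

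The proof of Lemma \ref{lemm:outer} applies to $g_1$ and $g_2$ and gives the same estimates, with $g_1-g_2$ in place of $g-\bar g$. The volume bounds of Lemma \ref{lemm:volume} also carry over. Let $\kappa<\frac{n-2}2$ be the largest of the constants \eqref{eq:kappa} for the expanders of the cones $\cC_i$. We first use Theorem \ref{theo:main} to identify the tangent flows.

\begin{lemm}\label{lemm:tangent}
As $t\to0$, the flow $g_1$ satisfies $\sec\geq-o(1)/t$ and $R\leq(\kappa+o(1))/t$. Moreover, there are times $s_j\to0$ and diffeomorphisms $\Psi_j:M_1\to M_2$ such that $h_j=\Psi_j^*g_2(s_j)-g_1(s_j)$ satisfies, for all $k$,
\[
s_j^{k/2}\sup|\nabla^kh_j|\to0,\qquad s_j^{-n/2}\int_{M_1}|h_j|^2\to0.
\]
\end{lemm}

\begin{proof}
Fix $a\in\{1,2\}$, an end of $Z$ with cone $\cC$, and any sequence $s_j\to0$. Put $g^j(t)=s_j^{-1}g_a(s_jt)$ and $r_j=r/\sqrt{s_j}$, and choose base points in this end with $r_j=1$. By Hamilton's compactness theorem, a subsequence converges to a complete flow $(M_\infty,g_\infty(t))_{t>0}$ with $|\Rm|\leq\alpha/t$ and $R\geq0$.

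We check that the limit comes out of $\cC$. For large fixed $L$, the component of $\{r_j\leq L\}$ containing the base point has a unit neighborhood of volume at most $CL^n$ in $g^j(1)$. By the curvature and injectivity radius bounds, its diameter is bounded independently of $j$. For each $\delta>0$, the functions $\max\{r_j,\delta\}$ are uniformly Lipschitz for $g^j(\delta^2/\Lambda)$, and hence for $g^j(1)$. So, along a subsequence, $r_j$ converges to a continuous proper function $r_\infty$.

By the estimates of Lemma \ref{lemm:outer}, the rescaled cone coordinates subconverge to a diffeomorphism from $\cC$ onto $\{r_\infty>0\}$. In these coordinates $g_\infty(t)\to g_\cC$ smoothly as $t\to0$. The bound $\vol\{r_j\leq\delta\}\leq C\delta^n$ passes to the limit. Thus Definition \ref{defi:out} holds, and Theorem \ref{theo:main} identifies the limit, together with its cone coordinates, with $(N,\bar g(t))$.

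The sequence $s_j$ was arbitrary, and $t|\Rm|\leq Ct/r^2$ where $r^2\geq\Lambda t$. This proves the curvature statements.

Now choose one sequence that works for both flows and all ends. On a fixed annulus, the convergence maps from $N$ to $M_a$ differ from the rescaled cone coordinates by maps tending smoothly to the identity. So we may modify them to agree with those coordinates there. Composing the maps for $a=1$ and $a=2$ gives diffeomorphisms $\Psi_j$ that equal the identity of $Z$ on $\{r_j\geq L\}$, for a fixed $L$. The rescaled tensors $h_j$ tend smoothly to zero where $r_j$ is bounded. Together with their derivatives they are uniformly $O(r_j^{-n})$, by Lemma \ref{lemm:outer}. Both limits follow.
\end{proof}

Let $\hat g=g_1+h$ be the Ricci--DeTurck flow with background $g_1(t)$ and with $h(s_j)=h_j$. Then $\hat g(t)=\Psi_j(t)^*g_2(t)$, where the diffeomorphisms $\Psi_j(t)$ move with speed $O(|\nabla h|)$. While $|h|\leq\epsilon$, the tensor $h$ satisfies
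\[
\nabla_th=\hat g^{ab}\nabla_a\nabla_bh+2\Rm(h)+O\big(|\Rm||h|^2+|\nabla h|^2\big),
\]
with all derivatives and curvatures taken with respect to $g_1(t)$.

Let $\nu_i$ be the eigenvalues of $h$. For a curvature tensor with nonnegative sectional curvatures,
\[
\bangle{\Rm(h),h}=\sum_{i\neq j}\sec_{ij}\nu_i\nu_j\leq\sum_i\Ric_{ii}\nu_i^2\leq\tfrac12R|h|^2.
\]
By Lemma \ref{lemm:tangent}, this holds for $g_1(t)$ up to an error $o(1)|h|^2/t$. So we can fix $\epsilon$ and $T_0$ small, independently of $j$, such that
\[
\frac{d}{dt}\int|h|^2\leq\int\Big(4\bangle{\Rm(h),h}-R|h|^2+\frac{C\epsilon}{t}|h|^2\Big)\leq\frac{n}{2t}\int|h|^2
\]
as long as $t\leq T_0$ and $|h|\leq\epsilon$. Thus $t^{-n/2}\int|h|^2$ is non-increasing, and its initial value tends to zero as $j\to\infty$.

Parabolic estimates give $|\nabla^kh|\leq C_kt^{-k/2}$ while $|h|\leq\epsilon$. With the injectivity radius bound, this implies
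\[
\sup|h|^{n+2}\leq Ct^{-n/2}\int|h|^2.
\]
For large $j$, therefore, $|h|$ never reaches $\epsilon$ and the flow exists on $[s_j,T_0]$. Moreover $h\to0$ smoothly on compact subintervals of $(0,T_0]$.

A subsequence of the $\Psi_j(t)$ now converges to a time-independent diffeomorphism $\Psi$ with $\Psi^*g_2(t)=g_1(t)$ for $t\leq T_0$. Uniqueness of the Ricci flow on closed manifolds extends this identity up to time $T$. \qed

\appendix
\section{Expanders of small scalar curvature}

\begin{proof}[Proof of Corollary \ref{coro:FIK}]
We recall the construction of the shrinker from \cite{FIK}. It is a $U(m)$-invariant K\"ahler metric. Let $x$ be the derivative of its K\"ahler potential with respect to $\log|z|^2$, and write the second derivative as $F(x)$. The soliton equation reads
\[
F'+\Big(\frac{m-1}{x}-\mu\Big)F=m-x
\]
for a constant $\mu>0$. Smoothness along the exceptional divisor requires $F(m-1)=0$, and completeness forbids exponential growth of $F$. These conditions determine $\mu$ by
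\begin{equation}\label{eq:mu}
\int_{m-1}^\infty(x-m)\,x^{m-1}e^{-\mu x}\,dx=0.
\end{equation}
Then $F\sim x/\mu$, and the asymptotic cone is $\CC^m\setminus\{0\}$ with K\"ahler potential $|z|^{2/\mu}$.

Let $\mathbb E$ denote the average over $(m-1,\infty)$ with weight $x^{m-1}e^{-\mu x}$. Equation \eqref{eq:mu} says that $\mathbb E[x]=m$. Integrating the derivative of $(x-m+1)x^{m-1}e^{-\mu x}$ gives
\[
\mu=1+(m-1)\,\mathbb E\Big[1-\frac{m-1}{x}\Big].
\]
Jensen's inequality gives $\mathbb E[1/x]>1/m$, and therefore
\[
1<\mu<2-\frac1m.
\]

For each $\mu>1$, Cao \cite{Cao} constructed a $U(m)$-invariant K\"ahler expander on $\CC^m$ with positive sectional curvature that is asymptotic to this cone. Its soliton field is a constant multiple of the Euclidean position vector field. It equals $\frac12r\partial_r$, where $r$ is proportional to $|z|^{1/\mu}$, so the multiple is $\mu/2$. Hence $\bar\nabla^2f=\frac\mu2\bar g$ at the origin. With $n=2m$, this gives
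\[
\kappa=m(\mu-1)<m-1=\frac{n-2}{2},
\]
and Theorem \ref{theo:main} applies. In dimension four, $\mu=\sqrt2$ and $\kappa=2\sqrt2-2$.
\end{proof}

Under the hypotheses of Corollary \ref{coro:link}, Deruelle's theorem \cite{Der} provides an expander with nonnegative curvature operator that is asymptotic to the cone. The corollary therefore follows from Theorem \ref{theo:main} and the next estimate.

\begin{prop}
Let $(N,\bar g,f)$ be an expander with nonnegative sectional curvature asymptotic to the cone over $(S^{n-1},\gamma)$. Then
\[
2\kappa\leq\max\tr_\gamma g_{S^{n-1}}-(n-1).
\]
\end{prop}

\begin{proof}
Put $\Theta=1+\max\tr_\gamma g_{S^{n-1}}$. For small $\delta>0$, choose a smooth function $\beta(r)\leq r$ that vanishes for $r\leq\delta^2$, equals $r$ for $r\geq\delta$, and has $0\leq\beta'\leq1+2\delta$. Regard $S^{n-1}$ as the unit sphere in $\RR^n$. If $s\leq\delta$ is small enough, the map $(r,\omega)\mapsto\beta(r)\omega$ from $(N,\bar g(s))$ to $\RR^n$ has energy density at most $\Theta'=\Theta+C\delta$.

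Let $y$ solve $\bar\Box y=0$ with this initial value at time $s$. Since $\bar\Box|dy|^2\leq0$, we have $|dy|^2\leq\Theta'$. By \eqref{eq:soliton}, $\bar\Box(4tf_t)=-2n$. So
\[
G=|y|^2+2(\Theta'-n)t-4tf_t
\]
is a supersolution of the heat equation, of at most quadratic growth.

At time $s$ we have $2sX=r\partial_r$ and $\bar g(s)\leq g_\cC$. Hence $4sf_s=4s^2(|X|^2+\bar R)\leq r^2+4\kappa s$, and $G\geq-C\delta$ at that time. By the maximum principle, the same bound holds at time $1$.

The map $y(\cdot,1)$ differs from $r\omega$ by a bounded amount, so it has degree one and vanishes somewhere. At such a point, $4\kappa\leq4f\leq2(\Theta'-n)+C\delta$. Letting $\delta\to0$ proves the estimate.
\end{proof}

\end{document}
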